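\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}

\begin{document}

\title{Proof of the conjectured Tsirelson bound of the CGLMP inequality
for any number of outcomes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The maximal quantum violation of the Collins--Gisin--Linden--Massar--Popescu
inequality with $d$ outcomes is determined for every $d$. As conjectured, it
is given by the largest eigenvalue of an explicit $d\times d$ Toeplitz matrix.
Proofs were previously known for $d\le4$. The result extends to the chained
inequalities of Barrett, Kent and Pironio with any number of settings and
holds for commuting measurements on arbitrary Hilbert spaces. The optimal
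state and measurements are unique.
\end{abstract}

In 2002 Collins, Gisin, Linden, Massar and Popescu (CGLMP) found what has
become the standard Bell inequality for measurements with $d$ outcomes
\cite{cglmp}. Barrett, Kent and Pironio extended it from two to $m$
measurements per party \cite{bkp}. Let $X_0,\dots,X_{2m-1}$ be the outcomes,
with even indices for Alice and odd indices for Bob, and put $X_{2m}=X_0+1$.
Write $[x]\in\{0,\dots,d-1\}$ for the residue of $x$ modulo $d$. Local hidden
variables obey
\[
 I=\sum_{n=0}^{2m-1}\big\langle[X_n-X_{n+1}]\big\rangle\ \ge\ d-1 ,
\]
and $m=2$ is the CGLMP inequality. The smallest value of $I$ allowed by quantum
theory is its Tsirelson bound. To describe it, consider the $d\times d$ matrix
\[
 T_{jl}=\frac{\sin\big((1-\frac1m)\,\pi(j-l)/d\big)}{\sin\big(\pi(j-l)/d\big)}
 \quad(j\ne l),\qquad T_{jj}=1-\frac1m,\qquad 0\le j,l<d .
\]
It is symmetric with positive entries. Its largest eigenvalue $\Lambda$ is
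therefore simple and has a unit eigenvector $\lambda$ with all $\lambda_j>0$.
For $m=2$ one has $2T_{jl}=\sec(\pi(j-l)/2d)$.

Ac\'{\i}n, Durt, Gisin and Latorre noticed that a partially entangled state
violates the CGLMP inequality more strongly than the maximally entangled one
\cite{adgl}. Their computations led to the following statement, which Zohren
and Gill formulated for all $d$ \cite{zg}.

\medskip
{\bf Conjecture} For $m=2$ and every $d$, the smallest quantum value of $I$ is
$2(d-\Lambda)-1$. It is attained by Fourier measurements on the state with
Schmidt coefficients $\lambda_j$.
\medskip

Zohren and Gill work with the quantity $(I+1)/d$. The original CGLMP
expression, whose local bound is $2$, equals $4-2I/(d-1)$. Its conjectured
maximum is thus $(4\Lambda-2)/(d-1)$, which is $2\sqrt2$, $2.9149$, $2.9727$,
$3.0157$ for $d=2,3,4,5$.

The case $d=2$ is Tsirelson's theorem \cite{tsirelson}, extended to all $m$ by
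Wehner \cite{wehner}. Ioannou and Rosset proved the conjecture for $d=3$ and
$d=4$ with sums of squares computed in exact arithmetic \cite{ir}. Semidefinite
programming confirms it to numerical precision for $d\le8$ \cite{npa} and, more
recently, for $d\le19$ \cite{hsu}. The limit $d\to\infty$ was settled in
\cite{zrgw}. Uniqueness of the optimal strategy is known for $d=2$
\cite{supic} and has been established numerically for $m=2$, $d=3$
\cite{bancal}. Exact bounds for all $m$ and $d$ exist for a different family of
inequalities, whose coefficients were chosen to suit the maximally entangled
state \cite{satwap}. I know of no proof of the Tsirelson bound of $I$ when
$m=2$ and $d\ge5$, or when $m,d\ge3$.

This note proves the conjecture for all $d$, together with its analogue for all
$m$, and shows that the optimal strategy is unique. The last step of the proof resembles
H\"agele's work on the Bessis--Moussa--Villani conjecture \cite{haegele}. He
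showed that a sum of words has nonnegative trace by using cyclicity to
rearrange it into terms $C^*C$. Such certificates are also the standard tool
for Bell operators \cite{npa,ir}, but for $I$ they have had to be found for one
$d$ at a time. Here cyclicity is replaced by the relation (\ref{balance})
below, an analogue of ${\rm Tr}\,aFF^*={\rm Tr}\,aF^*F$. It is valid only at a
minimizer, and with its help one formula supplies the squares for all $m$ and
$d$. The general idea of combining sums of squares with first-order optimality
conditions appears in \cite{nds} and, for operators, in \cite{akgvn}.

Throughout, $m,d\ge2$, inner products are linear in the second argument, and
\[
 \omega=e^{2\pi i/d},\qquad \zeta=e^{2\pi i/m},\qquad
 \varepsilon=\frac1{2m},\qquad t_j=\frac{2\pi j}{d},\qquad
 \mu=\frac{d-\Lambda}2 .
\]
The points $t_j$, $j\in\mathbb Z$, are called nodes, and $\omega^x$ means
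$e^{2\pi ix/d}$.

A {\it strategy} consists of a unit vector $\psi$ in a Hilbert space $H$ and
unitaries $U_n=\omega^{X_n}$, $0\le n<2m$, such that $U_n^d=1$ and each $U_n$
with even $n$ commutes with each $U_n$ with odd $n$. Mixed states and POVMs give
no further correlations, by purification and Naimark dilation (see \cite{fritz}
for the commuting setting). Put $U_{2m}=\omega U_0$ and
$V_n=\omega^{-n\varepsilon}U_n$, so that $V_{2m}=V_0$ and
$V_n^d=e^{-i\pi n/m}$. The operator $K_n=[X_n-X_{n+1}]$ is self-adjoint with
spectrum in $\{0,\dots,d-1\}$, and
\begin{equation}\label{K}
 \omega^{K_n+\varepsilon}=V_nV_{n+1}^{-1},\qquad
 I+1=\sum_{n=0}^{2m-1}\ip{\psi}{(K_n+\varepsilon)\psi}.
\end{equation}
The {\it Fourier strategy} lives on $\mathbb C^d\otimes\mathbb C^d$. Let
$Z_ne_r=e_{r-1}$ for $1\le r<d$ and $Z_ne_0=e^{-i\pi n/m}e_{d-1}$, and take
\[
 V_n=Z_n\otimes1\ \ (n\text{ even}),\qquad
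 V_n=1\otimes Z_n^{\mathsf T}\ \ (n\text{ odd}),\qquad
 \psi=\sum_{r=0}^{d-1}\lambda_r\,e_r\otimes e_r .
\]
The eigenbases of the $Z_n$ are Fourier bases with equally spaced phase
offsets, as in \cite{cglmp,bkp}.

\medskip
{\bf Theorem} For all $m,d\ge2$, every strategy satisfies
\[
 I\ \ge\ m(d-\Lambda)-1 ,
\]
and the Fourier strategy attains equality.
\medskip

{\it Proof.} By (\ref{K}), the inequality to be shown is $I+1\ge2m\mu$.

Let $\cP$ be the span of the functions $e^{i(k+\varepsilon)t}$, $0\le k<d$.
A scalar or vector valued function $F$ of this form satisfies
$F(t+2\pi)=e^{i\pi/m}F(t)$. Its values at $d$ consecutive nodes can be
prescribed freely, and they determine it. Discrete Fourier inversion gives
\begin{equation}\label{N}
 -iF'(t_j)=\sum_{l=0}^{d-1}N_{jl}F(t_l),\qquad
 N_{jl}=\frac1d\sum_{k=0}^{d-1}(k+\varepsilon)e^{i(k+\varepsilon)(t_j-t_l)}
\end{equation}
for $0\le j<d$. The matrix $N$ is Hermitian with eigenvalues $k+\varepsilon$.
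Its diagonal entries are $(d-1)/2+\varepsilon$, and for $\tau=t_j-t_l\neq0$ we
have $N_{jl}=e^{i\varepsilon\tau}/(e^{i\tau}-1)$. Taking real parts,
\begin{equation}\label{reN}
 \re N_{jl}=\tfrac12(d\,\delta_{jl}-T_{jl}),\qquad
 \sum_l(\re N_{jl})\lambda_l=\mu\lambda_j .
\end{equation}
We shall use twice that a nonzero trigonometric polynomial of degree at most
$d-1$ has at most $2d-2$ zeros per period, counted with multiplicity.

\medskip
{\it The bound is attained.} In the Fourier strategy, the span of the vectors
$e_r\otimes e_r$ is invariant under $V_nV_{n+1}^{-1}$. For even $n$ this
operator acts on the coordinates by
\[
 (x_0,\dots,x_{d-1})\mapsto(x_1,\dots,x_{d-1},e^{i\pi/m}x_0).
\]
This is translation by $t_1$ on $\cP$, written in node values, so it equals
$\omega^N$. For odd $n$ it acts by the transposed matrix. Hence
$K_n+\varepsilon$ acts on this span as $N$ or $N^{\mathsf T}$. Since $\lambda$
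is real, (\ref{reN}) shows that each of the $2m$ terms in (\ref{K}) equals
$\mu$.

\medskip
{\it A larger problem.} A {\it configuration} consists of unitaries $J_j,L_j$,
$0\le j<d$, on a Hilbert space $\cK$, and of two $\cK$-valued functions
\[
 F(t)=\sum_{k=0}^{d-1}e^{i(k+\varepsilon)t}F_k,\qquad
 G(t)=\sum_{k=0}^{d-1}e^{-i(k+\varepsilon)t}G_k ,
\]
such that for all $j,l$
\begin{equation}\label{conf}
 J_j^m=L_j^m=1,\qquad J_jL_l=L_lJ_j,\qquad G(t_j)=J_jF(t_j)=L_jF(t_j).
\end{equation}
With the convention $J_{j+d}=\zeta^{-1}J_j$, $L_{j+d}=\zeta^{-1}L_j$, these
relations hold for all integers $j,l$. Define
\begin{align}
 S&=\sum_k\big(\|F_k\|^2+\|G_k\|^2\big)
   =\frac1d\sum_j\big(\|F(t_j)\|^2+\|G(t_j)\|^2\big),\label{S}\\
 E&=\sum_k(k+\varepsilon)\big(\|F_k\|^2+\|G_k\|^2\big)\nonumber\\
  &=\frac1d\sum_{j,l}\Big(N_{jl}\ip{F(t_j)}{F(t_l)}
     +\overline{N_{jl}}\,\ip{G(t_j)}{G(t_l)}\Big)\label{E1}\\
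  &=\frac1d\sum_j\im\Big(\ip{F(t_j)}{F'(t_j)}-\ip{G(t_j)}{G'(t_j)}\Big).
   \label{E2}
\end{align}
Here $j$ and $l$ run from $0$ to $d-1$. Any other $d$ consecutive nodes may be
used instead, because $N_{jl}$ depends only on $j-l$.

Every strategy yields a configuration. Write $A_x=V_{2x}$ and $B_x=V_{2x+1}$
for $x\in\mathbb Z_m$, and on $\cK=\mathbb C^m\otimes\mathbb C^m\otimes H$ put
\begin{align*}
 F(t)&=\sum_x|x,x\rangle\otimes e^{it(K_{2x}+\varepsilon)}\psi, &
 J_j&=\sum_x|x+1\rangle\langle x|\otimes1\otimes A_{x+1}^jA_x^{-j},\\
 G(t)&=\sum_x|x+1,x\rangle\otimes e^{-it(K_{2x+1}+\varepsilon)}\psi, &
 L_j&=\sum_y1\otimes|y-1\rangle\langle y|\otimes B_{y-1}^{-j}B_y^{j}.
\end{align*}
By (\ref{K}), the exponentials factorize at the nodes:
\[
 F(t_j)=\sum_x|x,x\rangle\otimes A_x^jB_x^{-j}\psi,\qquad
 G(t_j)=\sum_x|x+1,x\rangle\otimes A_{x+1}^jB_x^{-j}\psi .
\]
This gives the last relation in (\ref{conf}). The products in $J_j^m$ and
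$L_j^m$ telescope to $1$, and $J_j$ commutes with $L_l$ because Alice's
operators commute with Bob's. The formulas for $J_j$ and $L_j$ agree with our
convention for all $j\in\mathbb Z$. Finally, $S=2m$ and $E=I+1$. It therefore
suffices to prove that every configuration satisfies
\begin{equation}\label{goal}
 E\ \ge\ \mu S .
\end{equation}
The gain from this enlargement is that the operators at different nodes can now
be varied independently.

\medskip
{\it Minimizers.} The infimum of $E/S$ over configurations with $S>0$ is
attained. To see this, take a minimizing sequence with $S=1$. The $J_j$ and
$L_j$ represent the countable group $\Gamma$ that is the direct product of two
free products of $d$ copies of $\mathbb Z_m$. The numbers
$\ip{gF(t_j)}{g'F(t_l)}$, with $g,g'\in\Gamma$ and $0\le j,l<d$, are bounded by
$d$, so they all converge along a subsequence. The limit is a positive
semidefinite kernel on $\Gamma\times\{0,\dots,d-1\}$ that is invariant under
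left multiplication. It is thus the Gram matrix of vectors $gx_j$ in a unitary
representation of $\Gamma$. Put $F(t_j)=x_j$ and $G(t_j)=J_jx_j$. The
quantities $\|J_jF(t_j)-L_jF(t_j)\|^2$, $S$ and $E$ are linear in finitely many
entries of the kernel, so we obtain a minimizing configuration.

Let $\cA$ be the unital $*$-algebra generated by the $J_j$. I claim that every
minimizer satisfies
\begin{equation}\label{balance}
 \ip{F(t)}{aF(t)}=\ip{G(t)}{aG(t)}\qquad
 \text{for all }a\in\cA\text{ and all real }t .
\end{equation}
We may assume $a=a^*$. The difference $D(t)$ of the two sides is then a real
trigonometric polynomial of degree at most $d-1$. Since $a$ commutes with $L_j$
and $G(t_j)=L_jF(t_j)$, we have $D(t_j)=0$.

Now fix $j\in\{0,\dots,d-1\}$, and for real $\sigma$ make the replacements
\[
 F(t_j)\to e^{i\sigma a}F(t_j),\qquad G(t_j)\to e^{i\sigma a}G(t_j),\qquad
 J_j\to e^{i\sigma a}J_je^{-i\sigma a}.
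\]
Keep all $L_l$, and keep the data at the other $d-1$ nodes. This preserves
(\ref{conf}) and $S$. By (\ref{N}) and (\ref{E1}), the derivative of $E$ at
$\sigma=0$ is
\[
 \frac2d\re\Big(\ip{iaF(t_j)}{-iF'(t_j)}+\ip{iaG(t_j)}{iG'(t_j)}\Big)
 =-\frac1dD'(t_j),
\]
and it must vanish. So $D$ has $d$ double zeros per period. Therefore $D=0$,
which is (\ref{balance}).

\medskip
{\it The scalar solution.} Let $f\in\cP$ be the scalar function with
$f(t_j)=\lambda_j$ for $0\le j<d$, and write $f(t)=e^{i\varepsilon t}p(e^{it})$
with a polynomial $p$ of degree at most $d-1$. Equations (\ref{N}) and
(\ref{reN}) give
\begin{equation}\label{speed}
 \im f'(t_j)=\mu\lambda_j\qquad(0\le j<d).
\end{equation}
Consider $W(t)=\im\big(\overline{f(t)}\,f(t+t_1)\big)$, a real trigonometric
polynomial of degree at most $d-1$. For $0\le j\le d-2$ we have $W(t_j)=0$ and,
by (\ref{speed}),
\[
 W'(t_j)=-\mu\lambda_j\lambda_{j+1}+\lambda_j\,\mu\lambda_{j+1}=0 .
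\]
On the other hand, $W(t_{d-1})=\lambda_{d-1}\lambda_0\sin(\pi/m)>0$. The $d-1$
double zeros thus exhaust the zeros of $W$. Hence $W\ge0$, and $W>0$ away from
the nodes. In particular $f$ has no real zero, since it has none at the nodes.

Let $\varphi$ be a continuous argument of $f$ on $\mathbb R$. The continuous
function $\delta(t)=\varphi(t+t_1)-\varphi(t)$ has $\sin\delta\ge0$, so it stays
in a single interval $[2\pi\nu,2\pi\nu+\pi]$ with $\nu\in\mathbb Z$. It equals
$2\pi\nu$ at $t_0,\dots,t_{d-2}$ and $2\pi\nu+\pi/m$ at $t_{d-1}$. Adding these
values gives $\varphi(2\pi)-\varphi(0)=2\pi\nu d+\pi/m$. By the argument
principle, $\nu d$ is the number of zeros of $p$ in the unit disc. This number
lies between $0$ and $d-1$, so $\nu=0$. We conclude that $p$ has no zero in the
closed unit disc, and that
\begin{equation}\label{mono}
 \varphi(t+2\pi)=\varphi(t)+\frac\pi m,\qquad
 \varphi(t+t_1)>\varphi(t)\quad\text{if $t$ is not a node}.
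\end{equation}

It follows that
\[
 b(t)=\overline{f(\bar t)}\big/f(t)
\]
is holomorphic near the closed upper half-plane and is
$O(e^{(d-1+2\varepsilon)\im t})$ there. On the real axis $b=e^{-2i\varphi}$.
Together with (\ref{speed}) this gives
\begin{equation}\label{b}
 b(t+2\pi)=\zeta^{-1}b(t),\qquad b(t_j)=1\ \ (0\le j<d),\qquad
 b'(t_j)=-2i\mu\,b(t_j)\ \ (j\in\mathbb Z).
\end{equation}
For $s,j\in\mathbb Z$ define
\[
 b_s(t)=b(t-t_s),\qquad w_j(t)=\frac{b_{j+1}(t)-b_j(t)}{\zeta-1}.
\]
Then $b_{s+d}=\zeta b_s$ and $w_{j+d}=\zeta w_j$. For $0\le l<d$, the value
$b_s(t_l)$ is $1$ if $0\le s\le l$ and $\zeta$ if $l<s\le d$. Hence
\begin{equation}\label{hermite}
 w_j(t_l)=\delta_{jl},\qquad w_j'(t_l)=-2i\mu\,\delta_{jl}\qquad(0\le j,l<d).
\end{equation}

\medskip
{\it A polygon in the unit disc.} Fix a real $t$ that is not a node, and omit
it from the notation. For $|u|=1$ put
\[
 h_j(u)=\max_{r\in\mathbb Z_m}\re(\bar u\,\zeta^rw_j).
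\]
I claim that
\begin{equation}\label{poly}
 \sum_{j=0}^{d-1}h_j(u)\le1 .
\end{equation}
In other words, all sums $\sum_j\zeta^{r_j}w_j$ lie in the closed unit disc.

Write $b_s=e^{i\beta_s}$ with $\beta_s=-2\varphi(t-t_s)$. By (\ref{mono}), the
sequence $\beta_s$ is strictly increasing and $\beta_{s+d}=\beta_s+2\pi/m$.
With $\gamma_j=(\beta_j+\beta_{j+1})/2$ we get
\[
 w_j=\frac{\sin\big((\beta_{j+1}-\beta_j)/2\big)}{\sin(\pi/m)}\;
     e^{i(\gamma_j-\pi/m)},
\]
where the first factor is positive. Given $u=e^{i\theta}$, choose $s$ with
$\gamma_{s-1}\le\theta\le\gamma_s$. For $s\le j<s+d$ we have
$\gamma_s\le\gamma_j\le\gamma_{s-1}+2\pi/m$. So the argument
$\gamma_j-\pi/m-\theta$ of $\bar uw_j$ lies in $[-\pi/m,\pi/m]$, and the
maximum in $h_j(u)$ is attained at $r=0$. Since $h_{j+d}=h_j$, the sum in
(\ref{poly}) equals
\[
 \sum_{j=s}^{s+d-1}\re(\bar uw_j)
 =\re\Big(\bar u\,\frac{b_{s+d}-b_s}{\zeta-1}\Big)=\re(\bar u\,b_s)\le1 .
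\]
This proves (\ref{poly}).

For later use we record the case of equality. It requires $u=b_s$ for some $s$.
For $\theta=\beta_s$ the arguments above lie in the open interval
$(-\pi/m,\pi/m)$, so $r=0$ is the only maximizer when $s\le j<s+d$. Using
$w_{j+d}=\zeta w_j$ and (\ref{b}), we obtain for all $j$:
\begin{equation}\label{eqcase}
 \re(\bar b_s\,\zeta^rw_j)=h_j(b_s)\quad\Longleftrightarrow\quad
 \zeta^r=b(t_j-t_s).
\end{equation}

\medskip
{\it An integral formula.} For any configuration define
\begin{align*}
 \Theta(t)&=\sum_{j=0}^{d-1}w_j(t)J_j,\\
 \Phi(t)&=\ip{F(\bar t)}{F(t)}+\ip{G(\bar t)}{G(t)}
          -2\ip{G(\bar t)}{\Theta(t)F(t)}.
\end{align*}
The function $\Phi$ is holomorphic near the closed upper half-plane. It is
$2\pi$-periodic, because $\Theta(t+2\pi)=\zeta^{-1}\Theta(t)$. Its first two
terms are trigonometric polynomials of degree at most $d-1$. In the third term,
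$\|F(t)\|$ and $\|G(\bar t)\|$ are both $O(e^{-\varepsilon\im t})$. Hence
$\Phi(t)=O(e^{(d-1)\im t})$, and $\Phi(t)/\sin^2(dt/2)$ tends to $0$ uniformly
as $\im t\to+\infty$.

By (\ref{hermite}) we have $\Theta(t_j)=J_j$ and $\Theta'(t_j)=-2i\mu J_j$ for
$0\le j<d$. Since $G(t_j)=J_jF(t_j)$ and $J_j$ is unitary, $\Phi(t_j)=0$ and
\begin{align*}
 \Phi'(t_j)&=2\re\ip F{F'}+2\re\ip G{G'}-2\ip{G'}G-2\ip F{F'}+4i\mu\|G\|^2\\
 &=-2i\Big(\im\ip F{F'}-\im\ip G{G'}-\mu\big(\|F\|^2+\|G\|^2\big)\Big),
\end{align*}
with all functions evaluated at $t_j$. By (\ref{S}) and (\ref{E2}), these
derivatives add up to $-2id(E-\mu S)$.

Thus $\Phi(t)/\sin^2(dt/2)$ has at most simple poles at the nodes, with
residues $4\Phi'(t_j)/d^2$. Its integral over one period, along a path that
passes above the nodes, vanishes because the path can be moved to $+i\infty$.
The principal value of the integral over a real period is therefore $i\pi$
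times the sum of the residues, which is $(8\pi/d)(E-\mu S)$. Taking real parts,
\begin{equation}\label{int}
 E-\mu S=\frac d{8\pi}\int_0^{2\pi}\frac{\re\Phi(t)}{\sin^2(dt/2)}\,dt .
\end{equation}
This is an ordinary integral, since $\re\Phi$ vanishes to second order at the
nodes.

\medskip
{\it The sum of squares.} Now let the configuration be a minimizer, and fix a
real $t$ that is not a node. By (\ref{balance}), the map $aF(t)\mapsto aG(t)$,
$a\in\cA$, is well defined and isometric. Extend it by continuity, and by zero
on the orthogonal complement of $\cA F(t)$. The result is a partial isometry
$Y$ that commutes with $\cA$. Its Halmos dilation \cite{halmos}
\[
 R=\begin{pmatrix}Y&1-YY^*\\1-Y^*Y&-Y^*\end{pmatrix}
\]
is a unitary on $\cK\oplus\cK$. Let $\cA$ act diagonally, and identify $\cK$
with the first summand. Then $R$ commutes with $\cA$, and $RF(t)=G(t)$. Hence
\[
 \re\Phi(t)=2\,\big\langle F(t),\,
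 \big(1-\tfrac12R^*\Theta(t)-\tfrac12\Theta(t)^*R\big)F(t)\big\rangle .
\]
Let $J_j=\sum_r\zeta^r\Pi_{j,r}$ be the spectral decomposition of $J_j$, and
put
\[
 q(u)=1-\sum_{j=0}^{d-1}h_j(u),\qquad
 q_{j,r}(u)=h_j(u)-\re(\bar u\,\zeta^rw_j).
\]
These functions are continuous and nonnegative on the unit circle, the first by
(\ref{poly}) and the others by definition. Each projection $\Pi_{j,r}$ commutes
with $R$, and $\sum_r\Pi_{j,r}=1$. With
\[
 C=q(R)^{1/2},\qquad C_{j,r}=q_{j,r}(R)^{1/2}\,\Pi_{j,r}
\]
we therefore have
\begin{equation}\label{sos}
 1-\tfrac12R^*\Theta(t)-\tfrac12\Theta(t)^*R
 =C^*C+\sum_{j=0}^{d-1}\sum_{r\in\mathbb Z_m}C_{j,r}^*C_{j,r}.
\end{equation}
So $\re\Phi(t)\ge0$, and (\ref{int}) gives $E\ge\mu S$ for a minimizer. Then
(\ref{goal}) holds for every configuration, and the theorem is proved.

\medskip
{\bf Corollary} Suppose that a strategy attains $I=m(d-\Lambda)-1$. Restrict it
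to the smallest closed subspace that contains $\psi$ and is invariant under all
$U_n$. Then it is unitarily equivalent to the Fourier strategy. In particular,
for $d\ge3$ no strategy on a maximally entangled state, of any dimension, is
optimal.
\medskip

{\it Proof.} The configuration of such a strategy has $E=\mu S$, so it is a
minimizer. By (\ref{int}) and continuity, $\re\Phi$ vanishes on the real axis.
If $t$ is not a node, (\ref{sos}) then gives $CF(t)=0$ and $C_{j,r}F(t)=0$.

For $s\in\mathbb Z$ let
\[
 \cK_s=\{\xi\in\cK:\ J_j\xi=b(t_j-t_s)\,\xi\ \text{ for all }j\in\mathbb Z\}.
\]
By (\ref{b}), these spaces depend only on $s$ modulo $md$, and they are
orthogonal for different residues. They reduce all $J_j$ and $L_j$. Since
$CF(t)=0$, the vector $F(t)$ is a sum of eigenvectors of $R$ with eigenvalues
among the $md$ points $b_s(t)$. Since $C_{j,r}F(t)=0$, (\ref{eqcase}) shows
that the component with eigenvalue $b_s(t)$ lies in $\cK_s\oplus\cK_s$. Hence
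$F(t)\in\bigoplus_s\cK_s$. By continuity this holds for all real $t$, and by
(\ref{conf}) it holds for $G$ as well.

The components $F^s,G^s$ in $\cK_s$ form configurations. Each has $E\ge\mu S$,
and $E-\mu S$ is additive, so each has $E=\mu S$. At the nodes
$t_s,\dots,t_{s+d-1}$ we have $G^s=F^s$. By (\ref{reN}), (\ref{S}) and
(\ref{E1}) this means
\[
 \sum_{j,l=0}^{d-1}(\Lambda\delta_{jl}-T_{jl})
 \ip{F^s(t_{s+j})}{F^s(t_{s+l})}=0 .
\]
As $\Lambda$ is the largest eigenvalue and is simple, $F^s(t)=f(t-t_s)\xi_s$
with a vector $\xi_s\in\cK_s$. As $f$ has no real zeros, (\ref{conf}) gives
$L_j\xi_s=J_j\xi_s$ for all $j$.

We now return to $H$. Put $c_{j,r}=b(t_{j+r})/b(t_r)$ and
\begin{align*}
 H_r^A&=\{v\in H:\ A_{x+1}^jA_x^{-j}v=c_{j,r}v\ \text{ for all }x,j\},\\
 H_r^B&=\{v\in H:\ B_{y-1}^{-j}B_y^{j}v=c_{j,r}v\ \text{ for all }y,j\}.
\end{align*}
These spaces depend only on $r$ modulo $d$. Within each family they are
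orthogonal for different residues, and each family is invariant under the
operators of the other party. The components $\xi^{x,y}\in H$ of $\xi_{-r}$
satisfy
\[
 A_{x+1}^jA_x^{-j}\xi^{x,y}=b(t_{j+r})\,\xi^{x+1,y},\qquad
 B_{y-1}^{-j}B_y^{j}\xi^{x,y}=b(t_{j+r})\,\xi^{x,y-1}.
\]
For $j=0$ this says that all components agree up to phases. It follows that
$\xi^{0,0}\in H_r^A\cap H_r^B$. Take the $|0,0\rangle$ component of
$F(t_j)=\sum_sf(t_j-t_s)\xi_s$, and collect the terms with equal $r=-s$ modulo
$d$, using $f(t+2\pi)=e^{i\pi/m}f(t)$. We find vectors $v_r$, independent of
$j$, with
\begin{equation}\label{vr}
 A_0^jB_0^{-j}\psi=\sum_{r=0}^{d-1}f(t_{j+r})\,v_r,\qquad
 v_r\in H_r^A\cap H_r^B .
\end{equation}

Let $v\in H_r^A$ with $0\le r<d$. The defining relation for $j=-1$ reads
$A_xv=c_{-1,r}A_{x+1}v$, where $c_{-1,0}=\zeta$ and $c_{-1,r}=1$ for $r\ne0$.
Thus
\begin{equation}\label{shift}
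 A_xv=A_0v\quad(r\neq0),\qquad A_xv=\zeta^{-x}A_0v\quad(r=0).
\end{equation}
Moreover,
\[
 A_{x+1}^jA_x^{-j}\,A_xv=c_{j-1,r}\,A_{x+1}v
 =\frac{c_{j-1,r}}{c_{-1,r}}\,A_xv=c_{j,r-1}\,A_xv .
\]
So $A_0$ maps $H_r^A$ into $H_{r-1}^A$. The same statements hold for the spaces
$H_r^B$, with $B_{-x}^{-1}$ in place of $A_x$. Since $A_0^d=1$ and
$B_0^d=e^{-i\pi/m}$, the operators $A_0^{-1}$ and $B_0$ raise the respective
index by one.

For $j=0$, (\ref{vr}) reads $\psi=\sum_r\lambda_rv_r$. For $j=1$, comparing
components in $H^A_{r-1}$ gives $A_0B_0^{-1}v_r=v_{r-1}$ when $1\le r<d$. In
particular $\|v_0\|=1$. The vectors
\[
 e_{r,r'}=A_0^{-r}B_0^{r'}v_0\in H_r^A\cap H_{r'}^B\qquad(0\le r,r'<d)
\]
are therefore orthonormal, and $\psi=\sum_r\lambda_re_{r,r}$. By (\ref{shift})
and its counterpart for Bob, $A_x$ acts on them as $Z_{2x}\otimes1$, and
$B_y^{-1}$ acts as $1\otimes\overline{Z_{2y+1}}=(1\otimes
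Z_{2y+1}^{\mathsf T})^{-1}$. This is the Fourier strategy. The matrices $Z_0$
and $Z_0^{-1}Z_2={\rm diag}(\zeta^{-1},1,\dots,1)$ generate all $d\times d$
matrices, and all $\lambda_r$ are positive. So the $e_{r,r'}$ span the smallest
invariant subspace containing $\psi$.

Finally, a maximally entangled state restricts to a trace on Alice's operators.
In the Fourier strategy this would force all $\lambda_r$ to be equal, and then
all row sums of $T$ would be equal. But the first two row sums differ by
\[
 T_{0,d-1}-T_{0,1}=
 \frac{2\sin\frac{\pi}{2m}\;
 \sin\big((1-\frac1m)(\frac\pi2-\frac\pi d)\big)}{\sin(\pi/d)},
\]
which is positive for $d\ge3$. This proves the corollary.

\medskip
{\it The case of a single party.} The formula (\ref{int}) involves only Alice's
operators $J_j$, which suggests that Bob's operators $L_j$ might be dropped
from (\ref{conf}). The following example shows that they cannot. On
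$\mathbb C^m$ take $F(t)=e^{i\varepsilon t}|0\rangle$ and
$G(t)=e^{-i\varepsilon t}|1\rangle$. Let $J_j$ be the cyclic shift with weights
\[
 J_j|0\rangle=e^{-2i\varepsilon t_j}|1\rangle,\qquad
 J_j|1\rangle=e^{2i\varepsilon t_j}|2\rangle,
\]
all other weights being $1$ and the labels being read modulo $m$. Then
$J_j^m=1$ and $G(t_j)=J_jF(t_j)$, while $E=\varepsilon S$. Now $\varepsilon$ is
the smallest eigenvalue of $N$. It is simple, and its eigenvector
$(e^{i\varepsilon t_j})_j$ is not a multiple of a real vector. Hence
$\mu=\ip\lambda{N\lambda}>\varepsilon$, and (\ref{goal}) fails. The reason is
that (\ref{poly}) bounds only the numerical radius of $\Theta(t)$, not its
norm. Bob's operators provide the relation (\ref{balance}), which makes this
weaker bound sufficient.

\medskip
To summarize, the CGLMP inequality and its chained versions have the Tsirelson
bound $m(d-\Lambda)-1$ for all $m$ and $d$, and the Fourier strategy is the
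only one that reaches it. The squares in (\ref{sos}) depend on the minimizer
through $R$. The proof therefore does not decide whether a fixed level of the
semidefinite hierarchy is exact for all $d$, as the computations in
\cite{npa,hsu} suggest. Nor does it determine the optimum when the state is
required to be maximally entangled, which is the version posed in \cite{oqp}.
It would be worthwhile to make the corollary quantitative, and to try the same
use of optimality conditions on other Bell inequalities with cyclic symmetry.

\end{document}
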